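\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\A{\mathbb{A}}
\newcommand\PP{\mathbb{P}}
\newcommand\cO{\mathcal{O}}
\newcommand\cS{\mathcal{S}}
\newcommand\cT{\mathcal{T}}
\newcommand\cX{\mathcal{X}}
\newcommand\cY{\mathcal{Y}}
\newcommand\cZ{\mathcal{Z}}
\newcommand\gal{\mathrm{gal}}
\newcommand\PGL{\mathrm{PGL}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\vol}{vol}

\title{Sharp bounds on polynomials with small Galois group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
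Call a monic irreducible integral polynomial Galois if one of its roots generates its splitting field. We show that in every degree $n\ge5$ there are $O(B^{1+\epsilon})$ Galois polynomials with coefficients bounded by $B$. Both the exponent and the lower limit on $n$ are best possible. For $n\ge150$ we obtain an asymptotic formula. We also show, for every transitive $G\subseteq S_n$, that there are $O(B^{1+(n-1)/\ind(G)+\epsilon})$ polynomials with Galois group $G$. The proofs use the uniform Bombieri--Lang theorem of Alp\"oge et al.
\end{abstract}

\maketitle

\section{Introduction}

Let $G\subseteq S_n$ be transitive. Write $P_n(B;G)$ for the number of monic $f\in\Z[X]$ of degree $n$, with coefficients in $[-B,B]$, whose Galois group is $G$ as a permutation group. The smallest transitive groups are the regular ones, those of order $n$. They occur exactly when $\Q[X]/(f)$ is a Galois extension of $\Q$, and we write $P_n^\gal(B)$ for their total contribution.

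Two methods are known to give small exponents for small groups. The first is due to Lemke Oliver and Thorne \cite{LOT}. Let $N_n(X;G)$ count the degree $n$ fields with group $G$ and absolute discriminant at most $X$. They showed that a bound $N_n(X;G)\ll X^e$ implies
\begin{equation}\label{eq:LOT}
P_n(B;G)\ll B^{1+(2n-2)e}(\log B)^{n-1},
\end{equation}
with a further saving of $B^{2/n}$ for primitive $G$. They deduced that $P_p(B;C_p)\ll B^{3-2/p+\epsilon}$ for odd primes $p$, and that $P_n^\gal(B)\ll B^{(3n+1)/4+\epsilon}$ for $n\ge5$. Bhargava \cite{Bha} lowered these exponents to $2$ and $3n/11+1.164$, and Lemke Oliver \cite{LO} lowered the second to $O(\sqrt n)$. See also \cite{BPa}.

The second method is due to Ben-Porath \cite{BPb}, whose work is the closest to ours. He uses the uniform Bombieri--Lang theorem to bound $P_n(B;G)$ through the Fujita invariants of subvarieties of $\A^n/G$. If every nonidentity element of $G$ moves at least $\mu$ letters, his method gives the exponent $1+(2n-2)/\mu+\epsilon$. For regular groups this is $3-2/n+\epsilon$.

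We take the second method as far as the true exponent.

\begin{theorem}\label{thm:galois}
For every $n\ge5$ and $\epsilon>0$, we have $P_n^\gal(B)\ll_{n,\epsilon}B^{1+\epsilon}$.
\end{theorem}

A single totally real cyclic field contributes $\gg B(\log B)^{n-1}$ polynomials (Lemma \ref{lem:lattice}), so the exponent is optimal. The theorem is false for $n=4$, where the polynomials $X^4+aX^2+b^2$ give $P_4^\gal(B)\gg B^{3/2}$ \cite{CD}. In larger degrees we find the asymptotic.

\begin{theorem}\label{thm:asymptotic}
For every $n\ge150$, we have
\[
P_n^\gal(B)=\frac{2^n}{n!}\Big(\sum_K\frac1{\sqrt{\Disc(K)}}\Big)B(\log B)^{n-1}+O_n\big(B(\log B)^{n-2}\big),
\]
where the sum, which converges, runs over the totally real Galois fields of degree $n$.
\end{theorem}

For the general statement, let $\ind(g)$ be $n$ minus the number of cycles of $g$, and let $\ind(G)$ be its minimum over $1\ne g\in G$.

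\begin{theorem}\label{thm:general}
For every transitive $G\subseteq S_n$ with $n\ge2$, and every $\epsilon>0$, we have
\[
P_n(B;G)\ll_{n,\epsilon}B^{1+\frac{n-1}{\ind(G)}+\epsilon}.
\]
\end{theorem}

Malle's conjecture \cite{Malle} predicts that the infimum of the admissible $e$ in \eqref{eq:LOT} is $1/\ind(G)$. Theorem \ref{thm:general} thus removes the hypothesis on number fields and replaces $2n-2$ by $n-1$. Since $\ind(G)\ge\mu/2$, it also contains the exponent $1+(2n-2)/\mu+\epsilon$.

All three theorems depend on the uniform Bombieri--Lang theorem, stated as Theorem \ref{thm:UBL}. According to \cite{BPb}, its proof is at present available only as a Lean formalization. We use it as a black box, and only in Proposition \ref{prop:count}.

That proposition, a variant of Ben-Porath's slicing argument, reduces the problem to constructing differential forms with few poles on algebraic families of polynomials. Ben-Porath multiplies a wedge of differentials of roots by differences of roots, and we do the same on large families. On small families we take traces of forms in which each root occurs at most once. Such a trace gives the exponent $1$ as soon as it is nonzero, and most of our work goes into showing that one of them is.

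\section{Integral points in families}

\begin{theorem}[Alp\"oge et al.\ \cite{UBL}; see {\cite[Theorem 2.16]{BPb}}]\label{thm:UBL}
For every $N$ there is a $C$ with the following property. If $Z\subseteq\A^N_{\overline\Q}$ is defined by polynomials of degree at most $N$, then $Z\cap\Q^N$ is covered by at most $C$ irreducible closed subsets of $Z$, defined by polynomials of degree at most $C$, each of which is a point or a positive-dimensional variety not of general type.
\end{theorem}

Let $\cZ\to T$ be a dominant morphism of irreducible affine $\Q$-varieties whose geometric generic fiber is irreducible and of general type. Consider the positive-dimensional subvarieties of fibers that have bounded degree and are not of general type. By a lemma of Davidson and Wooley \cite[Lemma 2.18]{BPb}, their union is constructible and is not dense in a general fiber. Hence
\begin{equation}\label{eq:fibers}
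\text{outside a proper closed subset of $\cZ$, each fiber has $O(1)$ rational points.}
\end{equation}

A \emph{family} $(k/k_0,z)$ of dimension $d\ge1$ consists of finitely generated fields $\Q\subseteq k_0\subset k$, with $k_0$ algebraically closed in $k$ and $\operatorname{trdeg}(k/k_0)=d$, and a tuple $z\in k^r$ with $k/k_0(z)$ finite. A \emph{model} is a smooth projective variety $Y/k_0$ with function field $k$, such that $(1:z)$ is a morphism to $\PP^r$ and the pullback $L$ of the hyperplane at infinity has simple normal crossings support $D$. The divisor $L$ is big, and we put
\[
\tau=\tau(k/k_0,z):=\min\{t\ge0:K_Y+D+tL\text{ is pseudo-effective}\}.
\]
For a generically finite morphism $\phi:Y'\to Y$, with $Y'$ smooth and $D'=\phi^{-1}(D)$ a simple normal crossings divisor, the logarithmic ramification divisor $K_{Y'}+D'-\phi^*(K_Y+D)$ is effective. It is exceptional if $\phi$ is birational, so $\tau$ does not depend on the model. For $t>0$, we have $\tau<t$ if and only if $K_Y+D+tL$ is big.

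The next lemma is the logarithmic form of a standard fact; compare \cite{LTT}.

\begin{lemma}\label{lem:cover}
If $(k/k_0,z)$ and $(k'/k_0',z)$ are families with $k\subseteq k'$ and $k_0\subseteq k_0'$, then $\tau(k'/k_0',z)\le\tau(k/k_0,z)$.
\end{lemma}

\begin{proof}
Adjoin to $k_0$ and $k$ a maximal subset of $k_0'$ that is algebraically independent over $k$. This extension of scalars preserves $\tau$ and makes $k'/k$ finite. Choose $Y'\to Y$ as above, with function field $k'$ and with a morphism to a variety with function field $k_0'$. For rational $t>\tau(k/k_0,z)$, a multiple of $K_Y+D+tL$ is effective. The same then holds for $K_{Y'}+D'+t\phi^*L$, and for its restriction to the generic fiber, which is a model of $k'/k_0'$.
\end{proof}

Let $\cX$ be an affine $\Q$-variety, let $z:\cX\to\A^r$ have finite fibers, and let $\cS\subseteq\cX(\Q)$ satisfy $z(\cS)\subseteq\Z^r$. Write $\cS(B)$ for the points of $\cS$ with $\max|z_i|\le B$. An \emph{$\cS$-family} is an irreducible locally closed $\cY\subseteq T\times\cX$, with $T$ an irreducible $\Q$-variety, such that the generic fiber over $T$ is geometrically irreducible of positive dimension and the points of $T(\Q)\times\cS$ are dense in $\cY$. It determines the family $(\Q(\cY)/\Q(T),z)$.

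\begin{proposition}\label{prop:count}
For every $\alpha>0$ there are $\delta>0$ and finitely many $\cS$-families with $\tau\ge\alpha$, such that only $O(B^{\alpha-\delta})$ points of $\cS(B)$ lie outside their images in $\cX$.
\end{proposition}

\begin{proof}
We prove this for the points on the fibers $\cY_s$ of an arbitrary locally closed $\cY\subseteq T\times\cX$, with the families and constants independent of $s\in T(\Q)$. We induct on the largest fiber dimension $d$, the case $d=0$ being clear, and then on $\dim\cY$.

We may take $\cY$ irreducible and discard any proper closed subset of it. We may also replace $T$ by the closure of the image of $\cY$, and then by a variety whose function field is the algebraic closure of $\Q(T)$ in $\Q(\cY)$; this splits each fiber into boundedly many. So we may assume that $\cY$ is an $\cS$-family, that $\cY$ and $T$ are affine, and that $\cY\to T$ is smooth with geometrically irreducible fibers of dimension $d$. If $\tau\ge\alpha$, we add $\cY$ to our list. Otherwise, choose integers $m\ge2$ and $N$ with $m\tau+1<N<m\alpha$.

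Let $\cZ$ be the $m$th fiber power of $\cY$ over $T$, with its $m$ copies of $z$. Let $Z$ be a model of its generic fiber dominating $Y^m$. The divisor $L_Z$ dominates the pullback of $L$ from each factor, so $K_Z+D_Z+m\tau L_Z$ is pseudo-effective. As $D_Z\le L_Z$, the divisor $K_Z+NL_Z$ is big. By Bertini's theorem and adjunction, a general polynomial of degree $N$ in the $mr$ coordinates cuts out a geometrically irreducible variety of general type. Choose such a polynomial $\Phi$ with integer coefficients. Then \eqref{eq:fibers} applies to the map $\cZ\to T\times\A^1$ given by $\Phi$. Let $F\ne0$ be a regular function on $\cZ$ vanishing on the excluded set. After shrinking $T$, its restriction to each $\cY_s^m$ is nonzero and is given by a polynomial of degree at most some fixed $N'$.

The proper hypersurface sections of degree at most $N'$ of the $\cY_s$ are the fibers of a morphism of relative dimension at most $d-1$. Apply the induction hypothesis to it. Let $\mathcal A$ be the set of points of $\cS(B)\cap\cY_s$ outside the images of the resulting families. If one of these sections contains more than $|\mathcal A|/2m$ points of $\mathcal A$, then $|\mathcal A|\ll B^{\alpha-\delta}$. If none does, then choosing points one at a time shows that $F\ne0$ on at least half of $\mathcal A^m$. Since $\Phi$ takes $O(B^N)$ values on $\mathcal A^m$, we get $|\mathcal A|\ll B^{N/m}$.
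\end{proof}

A \emph{$G$-family} is a family in which $z$ lists the coefficients of a monic separable $f\in k[X]$ with Galois group $G$, and $k$ is the function field of a $\Q$-variety with dense rational points. Every polynomial counted by $P_n(B;G)$ lifts to a rational point of $\cX=\A^n/G$. Let $\cS$ be the set of these lifts. The generic polynomial of an $\cS$-family has group contained in $G$, and specializes to polynomials with group $G$. So it defines a $G$-family, and we obtain the following.

\begin{corollary}\label{cor:count}
If $\tau<\alpha$ for every $G$-family, then $P_n(B;G)\ll B^{\alpha-\delta}$ for some $\delta>0$. If $\tau<\alpha$ for every $G$-family with $d<n$, then such a bound holds for the polynomials whose coefficients lie on any fixed hypersurface.
\end{corollary}

We bound $\tau$ by local computations. A \emph{place} $v$ is an extension to $\bar k$ of the valuation of a prime divisor $P\subset Y$. It is \emph{infinite} if $P\subseteq D$ and \emph{finite} otherwise. Let $\lambda(v)=\max_i\{0,-v(z_i)\}$ be the multiplicity of $P$ in $L$. For a $G$-family with roots $x_i$, Gauss's lemma gives $\lambda(v)=\sum_i\lambda_i(v)$, where $\lambda_i(v)=\max\{0,-v(x_i)\}$.

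Take local coordinates $t,u_2,\dots,u_d$ with $P=\{t=0\}$, and put
\[
A_v(y\,d\log t\wedge du_2\wedge\dots\wedge du_d):=v(y)\qquad(y\in\bar k).
\]
Puiseux expansions show that the derivations $t\partial_t$ and $\partial_{u_i}$ do not decrease $v$, and that $v(t\partial_ty)>0$ when $v(y)\ge0$. In particular,
\begin{equation}\label{eq:log}
A_v(d\log y_1\wedge\dots\wedge d\log y_d)\ge0\qquad(y_i\in\bar k^\times).
\end{equation}
We extend $A_v$ linearly to formal products $\omega$ of real powers of nonzero functions and top forms, in which the exponents of the forms add up to $1$. Suppose that $t_0\ge0$ and
\begin{equation}\label{eq:criterion}
A_v(\omega)\ge1\ \text{ at all finite }v,\qquad A_v(\omega)\ge-t_0\lambda(v)\ \text{ at all infinite }v.
\end{equation}
Then the geometric mean of the conjugates of $\omega$ gives an effective $\mathbb R$-divisor in the class of $K_Y+D+t_0L$, so $\tau\le t_0$.

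\section{Proof of Theorem \ref{thm:general}}

The argument is modeled on the base point free pencil trick. Fix a $G$-family and a model, and put $m=\ind(G)$. Let $\deg$ be any linear functional on $N^1(Y)_{\mathbb R}$ that is nonnegative on effective divisors. The degree of a torsion-free sheaf means that of its determinant, so sheaves matter only in codimension one. Put $b=\deg L$ and $\cT=T_Y(-\log D)$, so that $\deg\cT=-\deg(K_Y+D)$. By duality of cones and Corollary \ref{cor:count}, it suffices to prove
\begin{equation}\label{eq:clifford}
m\deg\cT\le(m+n-1)b.
\end{equation}

Let $x$ be a root of $f$, and let $\cO$ be the integral closure of $\cO_Y$ in $k(x)$. If $\Delta$ is the degree of its discriminant divisor, then $\deg\cO=-\Delta/2$. Every subsheaf of a direct sum of copies of $\cO$ has degree at most $0$. Indeed, the norm of a nonzero maximal minor of its matrix of conjugates maps a power of its determinant into $\cO_Y$.

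Next, $\Disc(f)$ is a section of $(2n-2)L$, and so
\begin{equation}\label{eq:disc}
(n-1)b=\Delta/2+\sum_P\delta_P\deg P,\qquad\delta_P\ge0.
\end{equation}
Here $\delta_P$ is the colength in $\cO_P$ of the order generated by $x$. For $P\subseteq D$ we use instead $1/(x-c)$, with $c$ a general constant.

Let $\mathcal N$ be the dual of $\mathcal I=\cO\cap x^{-m}\cO$ under the trace form. It has degree $mb+\Delta/2$. None of its subsheaves has larger degree, since the dual of any quotient of $\mathcal N$ lies in $\cO$. Consider the map
\[
\cT^{\oplus m}\to k(x),\qquad(\partial_0,\dots,\partial_{m-1})\mapsto\sum_jx^j\partial_jx.
\]
For a local section $y$ of $\mathcal I$ we have $v(yx^j\partial_jx)>-1$ at every place, so this product has regular trace. The image therefore lies in $\mathcal N$ and has degree at most $mb+\Delta/2$. By \eqref{eq:disc}, it remains to show that the kernel $\mathcal K$ has degree at most $\sum\delta_P\deg P$.

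On $\mathcal K$ define
\[
\eta_j=\sum_{i<j}x^{i-j}\partial_ix=-\sum_{i\ge j}x^{i-j}\partial_ix\qquad(1\le j<m).
\]
These embed $\mathcal K$ in $k(x)^{m-1}$, because a derivation of $k/k_0$ that kills $x$ is zero. The $\eta_j$ are integral at infinite places: use the first expression if $v(x)<0$ and the second otherwise. They are also integral at finite unramified places.

At a ramified divisor $P\not\subseteq D$, let $Q(X)$ be the reduction of $\sum_j\partial_j(t)X^j$ modulo $P$. If $Q=0$, then all the $\partial_j$ are tangent to $P$ and the $\eta_j$ are integral. We claim that the polynomials $Q$ arising from $\mathcal K$ form a space of dimension at most $\delta_P$. Granting this, a subsheaf of $\mathcal K$ of colength at most $\delta_P$ at each $P$ embeds in $\cO^{m-1}$, and \eqref{eq:clifford} follows.

To prove the claim, group the roots into Puiseux branches at $P$. For each constant term $u$ that occurs, choose a branch $x=u+ct^{q/e}+\cdots$ whose ramification index $e$ is largest. Suppose $e>1$, so that we may take $c\ne0$. The relation defining $\mathcal K$ makes $Q(x)\partial_tx$ integral. Hence $Q$ vanishes at $u$ to order at least $m_u:=\lceil e/q\rceil-1$. The discriminant of this branch contributes to $\delta_P$ an integer that is at least $(q-1)(e-1)/2$. In each of the cases $q=1$, $q=2$ and $q\ge3$, this integer plus $m_u$ is at least $e-1$. Any other branch through $u$, of index $e'\le e$, contributes at least $e'$ to $\delta_P$ through its resultant with the chosen one. Thus, if $g$ generates the inertia group,
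\[
\delta_P+\sum_um_u\ge\ind(g)\ge m.
\]
As $Q$ has degree less than $m$, the claim follows. \qed

\section{Families of Galois polynomials}

In this section and the next two, $G$ is regular of order $n\ge5$. Fix a $G$-family with splitting field $K$, and label the roots $x_g=g(x_1)$ for $g\in G$.

Algebraic independence of the $x_g$ over $k_0$ defines a matroid of rank $d$ on $G$, invariant under left translation. A $d$-element set $I$ is a \emph{basis} exactly when $dx_I:=\bigwedge_{i\in I}dx_i\ne0$, and we then call $G\setminus I$ a \emph{cobasis}. Averaging over the translates of a basis gives
\begin{equation}\label{eq:rank}
\operatorname{rank}(S)\ge|S|d/n\qquad(S\subseteq G).
\end{equation}
We shall use Rado's theorem: subsets of a matroid have independent representatives provided that, for every $j$, any $j$ of them together have rank at least $j$.

Let $v$ be a finite place with inertia group of order $e$. Let $N_v(I)$ be the number of pairs in $I$ lying in a common orbit of inertia. For such a pair $v(x_i-x_j)\ge1/e$, and we have
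\begin{equation}\label{eq:local}
A_v(dx_I)\ge\max\{1,N_v(I)\}/e.
\end{equation}
The bound $1/e$ holds because $v(t\partial_tx_i)\ge1/e$. For the other bound, write the roots in an orbit as constant linear combinations of eigenvectors $y_0,\dots,y_{e-1}$ of inertia, with $v(y_r)\ge r/e$. Each term in a wedge of $j$ of their differentials involves $j$ distinct $y_r$, whose valuations add up to at least $\binom j2/e$. Now apply \eqref{eq:log}.

Say that $\omega$ has \emph{cost} $c$ if $A_v(\omega)\ge-\sum c_g\lambda_g(v)$ at all infinite places, for some $c_g\ge0$ with sum $c$. Thus $dx_I$ costs $d$, and a factor $(x_i-x_j)^w$ with $w\ge0$ adds $2w$. Applying \eqref{eq:criterion} to the geometric mean of the conjugates, we find that
\begin{equation}\label{eq:cost}
\tau\le c/n\quad\text{if $\omega$ has cost $c$ and $A_v(\omega)\ge1$ at all finite places.}
\end{equation}

\begin{lemma}\label{lem:large}
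Let $\ell$ be the least prime factor of $n$. Put $\theta=d/n$ and $\nu=\max\{0,\frac{2\ell}{n(\ell-1)}-\theta^2\}$. Then $\tau\le1-(1-\theta)^2+(n-1)\nu$.
\end{lemma}

\begin{proof}
We first construct a random basis $I$ with $\Pr(i\in I)=\theta$ and $\Pr(i,j\in I)\le\theta^2$ for $i\ne j$, by a scaling argument as in \cite{Barthe}. Embed $K$ in $\mathbb C$, and let $p_I$ be the maximal minors of the matrix expressing the $dx_g$ in a basis of differentials. For $s\in\mathbb R^G$, give $I$ a probability proportional to
\[
|p_I|^2\exp\Big(\sum_{i\in I}s_i-\theta\sum_{i\in G}s_i\Big).
\]
This measure is determinantal with a Hermitian kernel, so $\Pr(i,j\in I)\le\Pr(i\in I)\Pr(j\in I)$; see \cite{Lyons}. The logarithm of the total weight is bounded below in $s$, since the exponents average to zero over the translates of one basis. Its gradient $(\Pr(i\in I)-\theta)_i$ therefore takes arbitrarily small values, and a limit of these measures is as required.

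Put $w_{ij}=\theta^2+\nu-\Pr(i,j\in I)\ge0$ and
\[
\omega=\prod_I(dx_I)^{\Pr(I)}\prod_{\{i,j\}}(x_i-x_j)^{w_{ij}}.
\]
At a finite unramified place $A_v(\omega)\ge1$. At a finite ramified place, $n(e-1)/2$ pairs lie in a common orbit, so \eqref{eq:local} gives $A_v(\omega)\ge\frac{n(e-1)}{2e}(\theta^2+\nu)\ge1$. The cost is $d+n(n-1)(\theta^2+\nu)-d(d-1)$, and we apply \eqref{eq:cost}.
\end{proof}

For $J\subseteq G$, let $U_J\subseteq K$ be the $k_0$-span of the squarefree monomials in the $x_j$ with $j\in J$. A \emph{trace form} is a form
\[
\Tr_{K/k}(u\,dx_I),\qquad|I|=d,\quad u\in U_{G\setminus I}.
\]
A trace form has $A_v\ge-\lambda(v)$ at infinite places. At finite places its order $A_v$ is positive by \eqref{eq:local}, and is an integer. Thus \emph{every trace form is a section of $K_Y+D+L$}.

To find nonzero trace forms we need the $k$-span $kU_J$ to be large. Call two generators of $K/k$ \emph{equivalent} if they lie in one orbit of $\PGL_2(k)$. The next lemma is in the spirit of the linear Cauchy--Davenport and Vosper theorems \cite{BSZ}.

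\begin{lemma}\label{lem:growth}
Let $y_1,\dots,y_r$ each generate an extension $K/k$ of degree $n$, with at most $a$ of them in any equivalence class. Let $S$ be the $k$-span of their squarefree monomials. Then
\begin{enumerate}
\item $\dim S\ge\min\{n,r+1\}$;
\item $\dim S\ge\min\{n-1,2r-a+1\}$;
\item if $S\ne K$ and $r\ge2$, then $2r\le n+\max\{a,2\}-2$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $y$ is a generator and $0\ne W\subsetneq K$ is a subspace, then $W+yW\ne W$. This gives (1).

Suppose that $\dim(W+yW)=\dim W+1=s$. Induction, applied to $W\cap y^{-1}W$, shows that $W+yW=\xi\langle1,y,\dots,y^{s-1}\rangle$ for some $\xi$. If $s\le n-2$, this space determines the class of $y$. Indeed, the embeddings of $K$ define $n\ge s+2$ points in general position in $\PP^{s-1}$, these lie on only one rational normal curve, and the conjugates of $y$ are their parameters on it.

Now assume $\dim S\le n-2$. While two inequivalent $y_j$ remain, deleting one of the two lowers the dimension by at least $2$. We end with $a'\le a$ generators, whose monomials span a space of dimension at least $a'+1$. This gives (2).

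For (3) we may assume $a\ge2$. Split the $y_j$ into two nonempty sets, with at most $\lceil a/2\rceil$ and $\lfloor a/2\rfloor$ members from each class. Let $S_1,S_2$ be the corresponding spans. If $p\ne0$ is orthogonal to $S$ under the trace form, then $pS_1$ is orthogonal to $S_2$. So $\dim S_1+\dim S_2\le n$, both dimensions are at most $n-2$, and (2) gives $2r-a+2\le n$.
\end{proof}

Let $H$ be the set of $h\in G$ for which $x_h=\gamma_h(x_1)$ with $\gamma_h\in\PGL_2(k)$. Then $x_{gh}=\gamma_h(x_g)$ for all $g$. So $H$ is a subgroup, isomorphic to a subgroup of $\PGL_2(k)$, and the equivalence classes of roots are the cosets $gH$. Specializing at a general rational point embeds $H$ in $\PGL_2(\Q)$. Hence $H$ is cyclic of order $1,2,3,4$ or $6$, or dihedral of order $4,6,8$ or $12$. For the same reason, the only roots of unity in $k$ are $\pm1$.

\section{Proof of Theorem \ref{thm:galois}}

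By Corollary \ref{cor:count}, we must show that $\tau\le1$ for every $G$-family. Let $V\subseteq\A^n$ be the Zariski closure over $\bar k_0$ of the point $(x_g)\in\bar k^n$. It is irreducible of dimension $d$.

We may assume that $V$ is stable under the affine group of the line, acting diagonally. To see this, adjoin indeterminates $c,c'$ to $k_0$ and $k$, and replace $x_g$ by $x_g'=cx_g+c'$. This does not change $\tau$. By Lemma \ref{lem:cover}, it then suffices to treat the $G$-family $k_0(x_g':g\in G)^G/k_0$, with the original $k_0$, and this family is stable. In particular, any two roots are now independent, and $d\ge2$.

Call $V$ \emph{homogeneous} if its closure in $(\PP^1)^n$ is stable under all of $\PGL_2$. Suppose that $V$ is homogeneous and that all trace forms vanish. Substituting $1/(x_g-w)$ for $x_g$ and clearing denominators gives, for every basis $I$ with complement $J$,
\begin{equation}\label{eq:homog}
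\sum_{g\in G}g(u\,dx_I)\prod_{j\in J}(w-x_{gj})=0\qquad(u\in U_J),
\end{equation}
identically in $w$.

Put $i=[G:H]$, and suppose $|H|\ge3$. The $\gamma_h$ are simultaneously conjugate over $\bar k$ to constant transformations. So $V$ lies in an irreducible homogeneous variety, parametrized by the conjugating element and one point for each coset. This variety has dimension at most $i+3$. Its dimension is at most $i+2$ for cyclic $H$, whose centralizer has dimension one. Therefore
\begin{equation}\label{eq:dim}
\text{if $V$ is not homogeneous, then $d\le i+2$, and $d\le i+1$ for cyclic $H$.}
\end{equation}

\subsection{The case $d=2$}
Here $V$ is the closure of one affine orbit. So all differences of roots are constant multiples of one of them, say $y$. Let $E$ be the largest ramification index at a finite place. Then $y^{E-1}dx_I$ satisfies \eqref{eq:cost} with cost $2E$, which suffices if $E<n$.

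If $E=n$, then $G$ is an inertia group, so it fixes the elements of $K$ algebraic over $k_0$. It thus multiplies $y$ by roots of unity in $k$, and $y^2\in k$. But $x_1$ differs from the mean of the roots by a constant multiple of $y$. So $K=k(y)$, contradicting $n\ge5$.

\subsection{The case $3\le d\le n/2$}
We suppose that all trace forms vanish and derive a contradiction. Under this supposition, $kU_J\ne K$ for every cobasis $J$.

First, $V$ is not homogeneous. Otherwise, putting $w=x_1$ in \eqref{eq:homog} gives a linear relation, with nonzero coefficients, among the values of all multi-affine polynomials at $d$ of the points $(x_{gj})_{j\in J}$. These points differ in every coordinate, and $|J|\ge d-1$. So a product of linear factors in distinct variables vanishes at all of them but one, which is impossible.

\emph{Suppose that $H=G$.} By \eqref{eq:dim}, $d=3$ and $G$ is dihedral of order $6$, $8$ or $12$. It has a normal cyclic subgroup $C$ of order $3$ or $4$. The nontrivial $\gamma_h$ with $h\in C$ share two fixed points $c,c'$. Neither is $\infty$, since $k$ has no root of unity of order $|C|$. Thus $\sum_{h\in C}x_{gh}$ is a rational function of $x_g$ of degree $|C|$, and so it generates $K^C$. Apply Lemma \ref{lem:growth}(1) to these sums, for the cosets other than $C$. It gives $K^C\subseteq kU_{G\setminus C}$. Hence $\Tr_{K/K^C}(dx_I)=0$ for every triple $I\subseteq C$.

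Write $y_1,y_2,\dots$ for the roots indexed by $C$, in cyclic order. The trace of $dy_1\wedge dy_2\wedge dy_3$ to $K^C$ is
\[
3\,dy_1\wedge dy_2\wedge dy_3\qquad\text{or}\qquad d(y_1+y_2)\wedge d(y_1-y_3)\wedge d(y_2-y_4),
\]
according as $|C|=3$ or $4$. In the second case the four points are harmonic, that is,
\[
(y_1+y_3-y_2-y_4)^2=(y_1-y_3)^2+(y_2-y_4)^2.
\]
In both cases it follows that $C$ has rank $2$. The roots in each coset of $C$ therefore form a constant configuration up to affine maps. So every $(x_g-c)/(c'-c)$ is constant, and $d\le2$, a contradiction.

\emph{Suppose that $H\ne G$.} We first observe that there cannot be cobases $J_0\cup\{j\}$ and $J_0\cup\{j'\}$ with
\begin{equation}\label{eq:exchange}
\dim kU_{J_0}\ge n-2\quad\text{and $x_j,x_{j'}$ inequivalent.}
\end{equation}
Indeed, the orthogonal complement of $kU_{J_0}$ would have dimension at most $2$, and would contain planes $p\langle1,x_j\rangle$ and $p'\langle1,x_{j'}\rangle$. Their equality makes $x_j$ and $x_{j'}$ equivalent. We also note that circuits have at least three elements. So an index outside a basis can be exchanged for either of at least two members of that basis.

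If a cobasis has at most $a$ elements in each class, Lemma \ref{lem:growth}(3) gives
\begin{equation}\label{eq:gap}
0\le n-2d\le\max\{a,2\}-2.
\end{equation}
If $|H|\le2$, this forces $n=2d$. There is then a cobasis $J$ with pairwise inequivalent members; for $|H|=2$ this follows from Rado's theorem and \eqref{eq:rank}. Any $j\in J$ can be exchanged for an inequivalent $j'$, and Lemma \ref{lem:growth}(2) gives \eqref{eq:exchange} with $J_0=J\setminus\{j\}$.

Now let $|H|\ge3$. By \eqref{eq:dim}, $n-2d\ge i(|H|-2)-4$, and $n-2d\ge i-2$ if $|H|=3$. With $a=|H|$, the inequality \eqref{eq:gap} gives $i\le3$. Since pairs are independent and $d\ge3$, Rado's theorem provides a basis meeting every class. So we may take $a=|H|-1$, which leaves only
\[
(n,d,|H|)=(6,3,3)\quad\text{or}\quad(8,4,4).
\]

In both cases there are two classes. We claim that $\dim kU_{J_0}=6$ for every triple $J_0$ meeting both. If not, then $x_g=\phi(x_1)$ for some $g\notin H$ and some $\phi\in k(X)$ of degree $2$. Then $\phi(\phi(x_1))=\gamma_{g^2}(x_1)$, which is a nontrivial equation of degree at most $5<n$. This proves the claim.

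For $n=6$, the complement of a basis meeting both classes now has $kU_J=K$, a contradiction. For $n=8$, three roots in the first class determine the fourth and all the $\gamma_h$, up to algebraic dependence. With one root in the second class they form a basis. Another root in the second class can be exchanged for one of the first three, and this gives \eqref{eq:exchange}.

\subsection{The case $d>n/2$}
In Lemma \ref{lem:large} we have $\nu=0$ unless
\[
(n,d)\in\{(5,3),(6,4),(7,4),(8,5),(9,5),(10,6)\}.
\]
The lemma gives $\tau\le6/7$ for $(7,4)$ and $\tau\le1$ for $(9,5)$, so four cases remain.

Let $W$ be the quotient of $K^G$ by the tangent space $\{(\partial x_g)_g:\partial\in\operatorname{Der}_{k_0}K\}$. Let $\varepsilon_g\in W$ be the images of the standard basis vectors. They are nonzero, and $J$ is a cobasis exactly when the $\varepsilon_j$ with $j\in J$ form a basis of $W$. Throughout, $I=G\setminus J$.

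\emph{The case $(5,3)$.} Here $H=1$, so $kU_S=K$ for any triple $S$, by Lemma \ref{lem:growth}(3). Let $j,j'$ be the other two indices, and choose $u\in U_S$ with $F=\Tr_{K/k}((x_j-x_{j'})u)\ne0$. At a finite ramified place $v(F)$ is a positive integer and $A_v(dx_I)\ge3/5$. So $F^{2/5}dx_I$ satisfies \eqref{eq:cost} with cost $5$.

\emph{The case $(10,6)$.} We have $N_v(I)\ge e$ for $e=5$ and $e=10$. If inertia is generated by an involution $g$, then $N_v(I)\ge1$, and $N_v(I)\ge2$ if $J$ contains an orbit of $g$. Since the $\varepsilon_j$ are not all proportional, some cobasis $J$ meets both cosets of $C_5$. If $G$ is dihedral, this $J$ contains orbits of at least three of the five involutions. If $G$ is cyclic, there is only one involution. Multiply $dx_I$ by $x_1-x_g$ for each of the at most two involutions left over. The result satisfies \eqref{eq:cost} with cost at most $10$.

\emph{The case $(6,4)$.} Let $G=C_6$. Since the $\varepsilon_j$ are not all proportional, some cobasis lies in a coset of $C_2$ or of $C_3$. If $g$ generates the other of these two subgroups, then $(x_1-x_g)dx_I$ satisfies \eqref{eq:cost} with cost $6$.

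Let $G\simeq S_3$, and suppose that all trace forms vanish. Any two involutions generate $G$, so $J=\{1,h\}$ is a cobasis for at least two involutions $h$. Such an $h$ fixes $dx_I$. Taking $u$ symmetric in $x_1$ and $x_h$, we obtain a relation
\[
\sum_{g\in G/\langle h\rangle}g(dx_I)\,q_g(X)=0,\qquad q_g(X)=(X-x_g)(X-x_{gh}).
\]
The three quadratics thus lie in a pencil. Its involution exchanges $x_g$ and $x_{gh}$ for every $g$, so it is defined over $k$, and $h\in H$. Hence $H=G$, and $V$ is homogeneous by \eqref{eq:dim}. Now \eqref{eq:homog} gives $\sum g(dx_I)q_g(X)q_g(w)=0$. At $w=x_1$ this makes two coprime quadratics proportional, a contradiction.

\emph{The case $(8,5)$.} Consider vector fields $\sum_j(a_j+b_jx_j)\partial/\partial x_j$ with $a_j,b_j\in\Q$. Contract the volume form of $\A^8$ with three of them whose images span $W$, and restrict to $V$. We obtain a nonzero combination $\omega$ of forms $u\,dx_I$ with $u\in U_J$. It has cost $8$, and \eqref{eq:local} gives $A_v(\omega)\ge1$ at finite places with $e\ne2$.

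Suppose that inertia is generated by an involution $g$. If $A_v(dx_I)=1/2$ for some $I$, then the $dx_j$ generate the differentials at $v$. The residues of the roots then have transcendence degree $4$, so $V$ contains the $4$-dimensional fixed space of $g$. Call an involution \emph{bad} if $V$ contains its fixed space. We have $A_v(\omega)\ge1$ unless $g$ is bad.

The same inequality holds if one of the three fields is $g$-invariant. Indeed, the volume form has degree $4$ in the differences $x_j-x_{gj}$ and their differentials. Contraction lowers this degree by at most one, and contraction with a $g$-invariant field does not lower it. So \eqref{eq:log} gives $A_v(\omega)\ge2\cdot\frac12$. It thus suffices to choose the fields so that each bad involution fixes one of them.

For a subgroup $A$, let $W_A\subseteq W$ be the span of the $A$-invariant fields. If $|A|=2$, then $W_A=W$, because the roots are distinct. This settles the case of at most three bad involutions. Otherwise $G$ is dihedral or $C_2^3$.

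If $|A|=4$, then $\dim W_A\le2$ by affine stability. Also $W_A\ne0$. If it were zero, $V$ would be stable under independent affine maps on the two cosets of $A$, and these would move the fixed space of a bad $g\notin A$ through a set of dimension $6$. For dihedral $G$ we can therefore use one field invariant under a Klein four-group, and one for each of the two remaining involutions.

For $G=C_2^3$, each involution $g$ lies in three subgroups of order $4$. They cover $G$, and their spaces $W_A$ add up to $W_{\langle g\rangle}=W$. By Rado's theorem we can choose one field from each, unless two of the spaces are the same line and the third is a plane. This cannot happen for all seven $g$, since each $A$ contains three involutions and $3\nmid7$. \qed

\section{Proof of Theorem \ref{thm:asymptotic}}

We treat fields of small discriminant by counting lattice points, and the rest by Proposition \ref{prop:count}. For a Galois number field $K$ of degree $n$, let $M_K(B)$ be its contribution to $P_n^\gal(B)$. Let $\Omega_B\subseteq K\otimes\mathbb R=\mathbb R^{r_1}\times\mathbb C^{r_2}$ consist of the elements whose characteristic polynomial has coefficients in $[-B,B]$.

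\begin{lemma}\label{lem:lattice}
Put $\Delta=|\Disc(K)|$ and $r=r_1+r_2$. Uniformly in $K$, we have
\[
M_K(B)=\frac{2^{r_2}\vol(\Omega_B)}{n\sqrt\Delta}+O(B^{1-\frac1n+\epsilon})\qquad\text{and}\qquad M_K(B)\ll\frac{B^{1+\epsilon}}{\sqrt\Delta}+B^{\frac12+\epsilon}.
\]
Moreover, $\vol(\Omega_B)=\frac{2^{r_1}\pi^{r_2}}{(r-1)!}B(\log B)^{r-1}+O(B(\log B)^{r-2})$.
\end{lemma}

\begin{proof}
The Mahler measure is $O(B)$ on $\Omega_B$. As in \cite{Widmer}, we cut $\Omega_B$ into $O(B^\epsilon)$ pieces according to the dyadic sizes of the $\max\{1,|x_\sigma|\}$. A diagonal map of determinant $1$ moves each piece into a ball of radius $O(B^{1/n})$.

Let $\mu_1\le\dots\le\mu_n$ be the successive minima of the image of $\cO_K$. Nonzero elements of $\cO_K$ have norm at least $1$ in absolute value, and those of its dual have norm at least $1/\Delta$. Hence $\mu_1\gg1$ and, by transference, $\mu_n\ll\Delta^{1/n}$. As $\prod\mu_j\asymp\sqrt\Delta$, we get $\mu_1\cdots\mu_j\gg\max\{1,\Delta^{j/n-1/2}\}$. The ball therefore contains
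\[
\ll\max_{0\le j\le n}\frac{B^{j/n}}{\mu_1\cdots\mu_j}\ll B\Delta^{-1/2}+B^{1/2}
\]
lattice points. Davenport's lemma \cite{Dav}, in the coordinates of a reduced basis, counts the points in each piece with error $O(B^{1-1/n})$. Of these, $O(B^{1/2})$ lie in proper subfields. Each polynomial has $n$ roots in $K$, so the two estimates follow.

Where all $|x_\sigma|\ge n$, the largest coefficient is the norm. The rest of $\Omega_B$ has volume $O(B(\log B)^{r-2})$. This gives the volume formula.
\end{proof}

\begin{proposition}\label{prop:strict}
If $n\ge150$, then every $G$-family with $d<n$ has $\tau<1$.
\end{proposition}

\begin{proof}
For $d\ge2\sqrt n$ this follows from Lemma \ref{lem:large}. For $d=1$ we have $\deg(K_Y+D)\ge-1$, so $\tau\le1/\deg L$. If $\deg L=1$, then $k=k_0(t)$ and $f=f_0+tf_1$ with $f_0,f_1\in k_0[X]$. Then $K=k_0(x_1)$, so $H=G$ and $n\le12$, which is excluded.

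For $2\le d<2\sqrt n$ we use induction. It suffices to find two trace forms that are linearly independent over $k_0$. Indeed, on a suitable model their ratio is a nonconstant morphism $\phi:Y\to\PP^1$, and $M=K_Y+D+L$ is such that $M-\phi^*\cO(1)$ is effective. The generic fiber of $\phi$ is a $G$-family of dimension $d-1$ over the algebraic closure of $k_0(\phi)$ in $k$. So $M$ is big on it. Then $M+N\phi^*\cO(1)$ is big for large $N$, and hence so is $M$.

Fix a basis $I$ and put $s=\lfloor\sqrt n\rfloor$. By \eqref{eq:rank}, any set of more than $n/2$ indices contains an independent pair. So we can choose a union $J_2\subseteq G\setminus I$ of $s$ disjoint independent pairs. The remaining set $J_1$ has more than $n-4\sqrt n>n/2+5$ elements. By Lemma \ref{lem:growth}(3) with $a=12$, the space $U_{J_1}$ contains a basis $u_1,\dots,u_n$ of $K/k$. The map
\[
u\mapsto\big(\Tr_{K/k}(uu_j\,dx_I)\big)_{1\le j\le n}
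\]
therefore embeds $U_{J_2}$ in the space of $n$-tuples of trace forms. It remains to show that $\dim_{k_0}U_{J_2}>n$.

For a finite-dimensional $k_0$-space $U\subset K$ and an element $y$ transcendental over $k_0$, we have
\[
\dim_{k_0}(U+yU)\ge\dim_{k_0}U+\dim_{k_0(y)}k_0(y)U.
\]
This holds because $\dim(U+yU+\dots+y^mU)$ has nonincreasing increments and is at least $(m+1)\dim_{k_0(y)}k_0(y)U$. By induction, $\dim_{k_0}U_J$ is at least the number of independent subsets of $J$. Each element of $J_2$ is independent of at least one member of each of our $s$ pairs. So $J_2$ has at least $1+2s+s^2>n$ independent subsets.
\end{proof}

\begin{proposition}\label{prop:tail}
Let $n\ge150$, and let $0<\eta<1$ be rational. The fields with $|\Disc(K)|>B^{2+\eta}$ contribute $O(B^{1-\delta})$ to $P_n(B;G)$, for some $\delta>0$.
\end{proposition}

\begin{proof}
Consider the $G$-invariant polynomials
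\[
F_0=\prod_gx_g^{2n}\cdot\big(\det(x_{gh}^{-1})_{g,h}\big)^2,\qquad F_1=\Disc(f).
\]
For each $g$, the monomial $\prod_{h\ne g}x_h^{2n}$ occurs in $F_0$. The two polynomials are coprime, since the group determinant equals $\pm1$ at each standard basis vector and so is not divisible by a difference of variables. At the roots of one of our polynomials, each $F_j$ is the discriminant of $n$ integers of $K$, and is $O(B^{2n})$. Thus $u=\Disc(K)$ divides both.

Let $\cX\subseteq(\A^n/G)\times\A^3$ be defined by $uu_0=F_0$ and $uu_1=F_1$. Let $a_j$ be the coefficients of $f$, and put
\[
z=\big(a_1^M,\dots,a_n^M,\ u^{M/2n},\ u_0^{M/(2n-2-\eta)},\ u_1^{M/(2n-2-\eta)}\big),
\]
where $M>0$ makes all exponents integers. Our polynomials lift to rational points at which $z$ is integral and $O(B^M)$. We apply Proposition \ref{prop:count} with $\alpha=1/M$.

Families whose coefficients lie on a hypersurface contribute $O(B^{1-\delta})$ polynomials, by Proposition \ref{prop:strict} and Corollary \ref{cor:count}. By Lemma \ref{lem:cover}, it therefore suffices to show that $\tau(\Q(Z)/\Q,z)<1/M$ for each geometrically irreducible $Z\subseteq\cX$ dominating $\A^n/G$.

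Such a $Z$ has dimension $n$ or $n+1$. Let $\omega_0$ be $\bigwedge d\log x_g$ in the first case and $\bigwedge d\log x_g\wedge d\log u$ in the second. Put $\omega=\omega_0\prod x_g$. At a place $v$, write
\[
E=A_v(\omega_0)\ge0,\qquad\Sigma=\sum_gv(x_g),\qquad\Lambda=\lambda(v)/M.
\]
Then $A_v(\omega)=E+\Sigma$ and $\Sigma\ge-\Lambda$.

For a nonzero polynomial $F$, replace $d\log x_g$ by $d\log F$ in $\omega_0$. By \eqref{eq:log}, we get $v(x_g\,\partial F/\partial x_g)\ge v(F)-E$. Any monomial of $F_0$ can be isolated by applying at most $C$ operators of the form $x_g\partial/\partial x_g-c$, where $C\ge2n$ depends only on $n$. Taking the monomial $\prod_{h\ne g}x_h^{2n}$ with $v(x_g)$ maximal, we obtain
\begin{equation}\label{eq:izumi}
v(F_0)\le CE+(2n-2)\Sigma.
\end{equation}

Put $\kappa=1/(3C)$. We check \eqref{eq:criterion} for $u^{-\kappa}\omega$. At an infinite place, $v(u)\le v(F_0)+(2n-2-\eta)\Lambda$. So \eqref{eq:izumi} gives
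\[
A_v(u^{-\kappa}\omega)\ge\big(1-\kappa(2n-2)\big)\Sigma-\kappa(2n-2-\eta)\Lambda\ge-(1-\kappa\eta)\Lambda.
\]

At a finite place, $0\le v(u)\le v(F_0)\le CA_v(\omega)$. If $v$ is unramified and $v(u)=0$, then $\omega$ is regular and $A_v(u^{-\kappa}\omega)\ge1$. In the other cases it is enough to show that $A_v(\omega)\ge3/2$. If $v$ is ramified, the proof of \eqref{eq:local} gives $A_v(\omega)\ge n(e-1)/2e\ge n/4$. If $v$ is unramified and $v(u)>0$, then $F_0$ and $F_1$ vanish on the center of $v$ in $\A^n$. This center has codimension at least $2$, so two local coordinates vanish on it, and \eqref{eq:log} gives $A_v(\omega)\ge2$. We conclude that $\tau\le(1-\kappa\eta)/M$.
\end{proof}

To finish, we use a bound of Lemke Oliver \cite{LO}: for every regular $G$ of order $n$, we have $N_n(X;G)\ll X^{c_0/\sqrt n+\epsilon}$, where $c_0<3.046$. For $n\ge150$ this is $O(X^{0.249})$, so $\sum_K|\Disc(K)|^{-1/2}$ converges with a power-saving tail.

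Take $\eta=1/200$, so that $0.249(2+\eta)<1/2$. We use the first estimate of Lemma \ref{lem:lattice} for $|\Disc(K)|\le B^{1/n}$, the second for $B^{1/n}<|\Disc(K)|\le B^{2+\eta}$, and Proposition \ref{prop:tail} for the remaining fields. This gives
\[
P_n(B;G)=\frac1n\sum_K\frac{2^{r_2}\vol(\Omega_B)}{\sqrt{|\Disc(K)|}}+O(B^{1-\delta}),
\]
where the sum runs over all Galois fields with group $G$. Inserting the volume formula and summing over $G$ proves the theorem. \qed

\section{Further examples}

Theorem \ref{thm:general} gives $P_n(B;A_n)\ll B^{(n+1)/2+\epsilon}$ for $n\ge3$. Ben-Porath \cite{BPb} proves the exponent $\lceil n/2\rceil+1$ for $n\ge6$, and reports a formal proof of $\lceil n/2\rceil+\epsilon$ for $n\ge8$. For some other groups, such as large product actions, his bounds are stronger than Theorem \ref{thm:general}.

The factor $n-1$ in Theorem \ref{thm:general} cannot be replaced by $cn$ with $c<1$, even for groups of large index. Let $p$ be an odd prime and let $n=rp$ with $r\ge2$. For almost all monic $g$ of degree $r$, the polynomial $g(X^p)$ has group $G=C_p^r\rtimes(S_r\times(\Z/p\Z)^\times)$, whose index is $p-1$. Hence
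\[
B^r\ll P_n(B;G)\ll B^{r+1+\frac{r-1}{p-1}+\epsilon}.
\]

Finally, we have not proved the formula of Theorem \ref{thm:asymptotic} for $5\le n<150$, where we obtain only the exponent. Proposition \ref{prop:strict} cannot extend to all these degrees. For $n=6$, $8$ and $12$, the orbits of a subgroup of $\PGL_2(\Q)$ of order $n$ form a pencil of Galois polynomials with $\tau=1$.

\begin{thebibliography}{BSZ17}

\bibitem[A+26]{UBL}
Alp\"oge et al.
\newblock Uniform Bombieri--Lang.
\newblock Lean formalization. Quoted here from \cite[Theorem 2.16]{BPb}.

\bibitem[Bar98]{Barthe}
F.~Barthe.
\newblock On a reverse form of the Brascamp--Lieb inequality.
\newblock {\em Invent. Math.}, 134:335--361, 1998.

\bibitem[Bha25]{Bha}
M.~Bhargava.
\newblock Galois groups of random integer polynomials and van der Waerden's conjecture.
\newblock {\em Ann. of Math. (2)}, 201(2):339--377, 2025.

\bibitem[BP26a]{BPa}
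O.~Ben-Porath.
\newblock Counting polynomials via Galois actions on root subsets.
\newblock {\em Preprint}, 2026. arXiv:2603.14617.

\bibitem[BP26b]{BPb}
O.~Ben-Porath.
\newblock Enumerative Galois theory via uniform Bombieri--Lang.
\newblock {\em Preprint}, 2026. arXiv:2612.46628.

\bibitem[BSZ17]{BSZ}
C.~Bachoc, O.~Serra, and G.~Z\'emor.
\newblock An analogue of Vosper's theorem for extension fields.
\newblock {\em Math. Proc. Cambridge Philos. Soc.}, 163:423--452, 2017.

\bibitem[CD20]{CD}
S.~Chow and R.~Dietmann.
\newblock Enumerative Galois theory for cubics and quartics.
\newblock {\em Adv. Math.}, 372:107282, 2020.

\bibitem[Dav51]{Dav}
H.~Davenport.
\newblock On a principle of Lipschitz.
\newblock {\em J. London Math. Soc.}, 26:179--183, 1951.

\bibitem[LO24]{LO}
R.~J. Lemke Oliver.
\newblock Enumerating Galois extensions of number fields.
\newblock {\em Preprint}, 2024. arXiv:2406.04033.

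\bibitem[LOT20]{LOT}
R.~J. Lemke Oliver and F.~Thorne.
\newblock Upper bounds on polynomials with small Galois group.
\newblock {\em Mathematika}, 66:1054--1059, 2020. arXiv:1910.02122.

\bibitem[LTT18]{LTT}
B.~Lehmann, S.~Tanimoto, and Y.~Tschinkel.
\newblock Balanced line bundles on Fano varieties.
\newblock {\em J. Reine Angew. Math.}, 743:91--131, 2018.

\bibitem[Lyo03]{Lyons}
R.~Lyons.
\newblock Determinantal probability measures.
\newblock {\em Publ. Math. Inst. Hautes \'Etudes Sci.}, 98:167--212, 2003.

\bibitem[Mal04]{Malle}
G.~Malle.
\newblock On the distribution of Galois groups. II.
\newblock {\em Experiment. Math.}, 13(2):129--135, 2004.

\bibitem[Wid16]{Widmer}
M.~Widmer.
\newblock Integral points of fixed degree and bounded height.
\newblock {\em Int. Math. Res. Not. IMRN}, (13):3906--3943, 2016.

\end{thebibliography}

\end{document}
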